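# Learning from Allowed Comparisons: Generalized Sorting with $O(n\log^2 n)$ Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** In generalized sorting, $n$ elements must be sorted using only the comparisons that are edges of a given graph. The best bound known to us for arbitrary graphs with $m$ edges is $\tilde O(\sqrt{mn})$ comparisons, which is $\tilde O(n^{3/2})$ for dense graphs, and it has been open whether a near-linear number always suffices. We show that it does. We give a randomized polynomial-time algorithm that is always correct and makes $O(n\log^2 n)$ comparisons in expectation, within a factor $O(\log n)$ of the lower bound for ordinary sorting. The main step is a learning result: after $O(n\log^2 n)$ queries, any acyclic orientation of any graph can be predicted with $O(n\log^2 n)$ expected mistakes. Its proof builds on the extreme-point argument that Jabbari, Rogers, Roth and Wu used to predict solutions of unknown linear programs.

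## 1 Introduction

We study sorting when only some pairs of elements may be compared. The algorithm is given a graph $G=(V,E)$ on $n$ vertices, which carry a hidden linear order

$$v_1\prec v_2\prec\dots\prec v_n \qquad\text{such that } \{v_i,v_{i+1}\}\in E \text{ for all } i<n. \tag{1}$$

Querying an edge reveals which of its endpoints comes first. Condition (1) says exactly that querying every edge would determine the order, and the goal is to determine it with few queries. This is the *generalized sorting* problem of Huang, Kannan and Khanna [6]. The complete graph gives ordinary sorting, so $\Omega(n\log n)$ queries are necessary in the worst case. Whether $\tilde O(n)$ queries suffice for every graph has, to our knowledge, remained open.

It is natural to view this as a prediction problem: query a few edges, guess the directions of the others, and then repair the wrong guesses. Lu, Ren, Sun and Zhang [11] showed that the repair costs $O(n\log n+M)$ queries if $M$ guesses are wrong. The difficulty lies in making $M$ small. An order that agrees with $Q$ uniformly random edges is only guaranteed to err on $\tilde O(mn/Q)$ of the $m$ edges, and balancing the two costs gives $\tilde O(\sqrt{mn})$. To do better, a learner must keep improving after its mistakes have become rare and expensive to find.

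### 1.1 Our Results

Both of our results hold for every graph and every hidden order, with or without condition (1).

**Approximate Orientation.** We give an algorithm that makes $O(n\log^2 n)$ queries and predicts the direction of every edge, with $O(n\log^2 n)$ mistakes in expectation (Theorem 1).

The idea is as follows. Suppose each vertex is responsible for about $D$ edges. If there are about $n$ mistakes, then finding one at random costs about $D$ queries, so we can afford only $O(n/D)$ examples. This is too few to learn an order on $n$ elements. We show that it is enough to select a constant fraction of each vertex's edges that avoids nearly all of the mistakes. Reweighting makes the selection reliable, and we then continue with the remaining edges.

**Exact Orientation.** Direct every edge from its earlier to its later endpoint, and let $k$ be the width of the resulting reachability order. We determine the direction of every edge with

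$$O(n\log^2 n+nk\log n)$$

expected queries, without knowing $k$ (Theorem 7). Condition (1) is the case $k=1$, so generalized sorting takes $O(n\log^2 n)$ expected queries. Each of the two terms is within a factor $O(\log n)$ of a lower bound.

We leave open whether $O(n\log n)$ queries suffice, and whether a deterministic algorithm can achieve a near-linear bound.

### 1.2 Related Work

Huang, Kannan and Khanna [6] gave the first subquadratic bound for generalized sorting, $\tilde O(n^{3/2})$. Kuszmaul and Narayanan [10] improved this to $\tilde O(\sqrt{mn})$, and determined the optimal bound when the edges off the hidden path are random. Near-linear bounds were also known for matching nuts and bolts [1] and for graphs with near-linearly many missing edges [2]. Jiang, Wang, Zhang and Zhang [8] obtained $\tilde O(nk+n^{3/2})$ for orientations of width $k$. The problem is a special case of sorting with priced comparisons [3].

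Our starting point is the algorithm `LearnHull` of Jabbari, Rogers, Roth and Wu [7], who do not consider sorting. It predicts the solution of an unknown linear program from the convex hull of earlier solutions. Their analysis observes that each edge of the unknown polytope is one-dimensional, and so holds at most two extreme samples. By symmetry, a fresh sample is rarely extreme. Such symmetry arguments go back to leave-one-out and backwards analysis [5, 13].

In our setting, each vertex $v$ plays the role of a polytope edge, and its extreme sample is the earliest sampled vertex known to come after $v$. The new obstacle is that we cannot observe which sample is extreme, because sampled vertices may be impossible to compare. We therefore run the argument in a surrogate order and transfer the conclusion by uniform convergence.

The reweighting step is a form of boosting by filtering [4, 12]. Using a few neighborhoods to constrain many vertices is also the idea behind the container method [9]. The algorithm of Section 4 is that of Lu et al. [11], adapted to width $k$. We include its proof for completeness.

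## 2 Model and Preliminaries

Let $G=(V,E)$ be a known simple graph with $n\ge2$ vertices, and let $\prec$ be a fixed hidden linear order on $V$. A *query* to $\{u,v\}\in E$ reveals whether $u\prec v$. The *true orientation* directs each edge from its earlier to its later endpoint. Every acyclic orientation of $G$ arises in this way.

The *width* is the largest size of a set of vertices no two of which are joined by a directed path in the true orientation. It equals $1$ if and only if (1) holds, and in that case the true orientation determines $\prec$.

**Definition 1.** A *prediction* assigns a direction to every edge. It need not be acyclic. A *mistake* is an edge whose predicted direction differs from its true direction.

The *Approximate Orientation Problem* asks for a prediction with few mistakes. The *Exact Orientation Problem* asks for one with no mistakes. All expectations are over the algorithm's randomness.

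We use the following standard bound.

**Fact 1** ([14, Theorem 8.3.23]). *There is an absolute constant $c_0\ge1$ with the following property. Let $\mathcal F$ be a class of $\{0,1\}$-valued functions on a finite set, of VC dimension at most $d$, where $d\ge1$. If $Z,Z_1,\dots,Z_s$ are i.i.d., then*

$$\mathbb E\,\sup_{f\in\mathcal F}\Big|\mathbb E f(Z)-\frac1s\sum_{i=1}^s f(Z_i)\Big|\le c_0\sqrt{d/s}.$$

We also use that the halfspaces $\{a\in\mathbb R^d:\theta\cdot a\ge0\}$, for $\theta\in\mathbb R^d$, have VC dimension at most $d$.

## 3 The Approximate Orientation Problem

This section presents the algorithm `LearnOrder`. Its proofs are in Appendix A.

**Theorem 1.** *For every graph and every hidden order, `LearnOrder` runs in polynomial time, makes $O(n\log^2 n)$ queries, and outputs a prediction with $O(n\log^2 n)$ mistakes in expectation.*

Every edge that has not yet been predicted is stored at one of its endpoints. The *list* $L_x$ consists of the other endpoints of the edges stored at $x$. To *query a list* is to query all of these edges. Let

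$$B_x=\{v\in L_x: v\prec x\}$$

be the set of entries that come before $x$. We call $(x,u)$ an *upper pair* if $u\in L_x\setminus B_x$.

Our two subroutines work on the lists of a set $X\subseteq V$ at a scale $D$, and we analyze them under the following condition. It places no restriction on the input, since `LearnOrder` arranges it by sampling.

**Assumption 1.** *$D$ is an integer with $2\le D\le n$, and every $x\in X$ satisfies (a) $D/2\le|L_x|\le D$ and (b) $|B_x|\ge|L_x|/3$.*

Section 3.1 shows how to select a sixth of every list while avoiding most upper pairs. Section 3.2 builds `LearnOrder` from this step, and Section 3.3 analyzes it.

### 3.1 `LearnCap` Algorithm

Set

$$b=\lceil 2000\,n/D\rceil,\qquad s=\lceil(400c_0)^2\rceil\, b,\qquad N=b+s.$$

Since $D\le n$, we have $ND=O(n)$. The input to `LearnCap` is a sequence $(x_1,u_1),\dots,(x_N,u_N)$, drawn independently from an arbitrary distribution $\mu$ on the upper pairs with first coordinate in $X$.

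The vertices in $P=\{x_1,\dots,x_b\}$ are the *pivots*. For a linear order $\sigma$ on $P$, let $\mathrm{rank}_\sigma(z)\in\{1,\dots,|P|\}$ be the position of $z$. The *cap* of a vertex $v\in V$ is

$$\mathrm{cap}_\sigma(v)=\min\{\mathrm{rank}_\sigma(z): z\in P,\ v\in B_z\},$$

where $\min\emptyset=\infty$. Thus the cap records the first pivot whose list shows it to be later than $v$. For an order $\pi$ on all of $V$, we write $\mathrm{cap}_\pi$ for the cap given by its restriction to $P$.

**Algorithm 1: `LearnCap`**

1. Query the lists of $x_1,\dots,x_N$.
2. Let $\pi$ be the lexicographically first linear order on $V$ that agrees with the answers from step 1. No other answers are used.
3. For every $x\in X$, output a set $h(x)$ of $\lceil|L_x|/6\rceil$ entries of $L_x$ with the smallest values of $\mathrm{cap}_\pi$, breaking ties arbitrarily.

The order $\pi$ is a topological sort of the answers and may be far from $\prec$. We use only that it agrees with those answers, and that it is unchanged when the $N$ samples are permuted. These two properties suffice for the extreme-point argument.

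**Lemma 2.** *Suppose Assumption 1 holds. Fix $i>b$ and, given the samples, draw $v_i$ uniformly from $B_{x_i}$. Then*

$$\Pr\big[\mathrm{cap}_\pi(v_i)\ge \mathrm{cap}_\pi(u_i)\big]\le\frac{6n}{D(b+1)}.$$

Lemma 2 concerns the samples that were used to construct $\pi$. To pass to fresh samples, we show that comparisons of caps form a class whose dimension depends on the number of pivots, and not on $n$.

**Lemma 3.** *Fix $P$, and let $f_\sigma(u,v)=\mathbf 1[\mathrm{cap}_\sigma(v)\ge\mathrm{cap}_\sigma(u)]$. As $\sigma$ ranges over the linear orders on $P$, the functions $f_\sigma$ form a class of VC dimension at most $b$.*

The two lemmas give the guarantee we need.

**Lemma 4.** *`LearnCap` makes at most $ND=O(n)$ queries. Under Assumption 1,*

$$\mathbb E\ \mu\big(\{(x,u):u\in h(x)\}\big)\le \frac1{80}.$$

### 3.2 `LearnOrder` Algorithm

Predicting $u\prec x$ for every $u\in h(x)$ could still cause $\Theta(nD)$ mistakes. The subroutine `Peel` therefore commits to an entry only after it has been selected often. It takes $X$ and $D$ as input and runs for

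$$R=\lceil 24\log_2(2D)\rceil$$

rounds. Each round applies the selection rules and then the update rules below. The lists stay fixed during these rounds.

**Prediction Information.** Every pair $(x,u)$ with $x\in X$ and $u\in L_x$ has a weight $\omega(x,u)$ and is either *open* or *closed*. Initially all pairs are open and have weight $1/D$. At the start of each round, every open pair has weight less than $1$.

**Selection Rules.**

- **S.1** Perform $2ND$ independent trials. In a trial, choose $x\in V$ and $j\in\{1,\dots,D\}$ uniformly. If $x\in X$, the list $L_x$ has a $j$-th entry $u$, and $(x,u)$ is open, then query $\{x,u\}$ with probability $\omega(x,u)$. The trial *succeeds*, and returns $(x,u)$, if this query is made and shows $x\prec u$.
- **S.2** If at least $N$ trials succeed, obtain $h$ by running `LearnCap` on the first $N$ returned pairs.
- **S.3** Otherwise, let $h(x)$ be the first $\lceil|L_x|/6\rceil$ entries of $L_x$, for every $x\in X$.

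**Update Rules.**

- **U.1** Double the weight of every open pair $(x,u)$ with $u\in h(x)$.
- **U.2** Multiply the weight of every other open pair by $39/40$.
- **U.3** Close every open pair $(x,u)$ whose weight is now at least $1$, and predict $u\prec x$.

After round $R$, `Peel` deletes the closed entries from their lists.

The full algorithm first finds, for each long list, a side of its owner on which many entries lie. It then peels the list from that side.

**Algorithm 2: `LearnOrder`**

1. Store each edge at an arbitrary one of its endpoints.
2. While $D=\max_x|L_x|$ is at least $2$, perform the following *stage*.
   - (a) For each $x$ with $|L_x|\ge D/2$, query $q=\lceil54\ln n\rceil$ entries of $L_x$, chosen independently and uniformly. Put $x$ in $X^-$ if at least half of them precede $x$, and in $X^+$ otherwise.
   - (b) Run `Peel` on $X^-$ at scale $D$.
   - (c) Run `Peel` on $X^+$ at scale $D$, with the reverse of $\prec$ in place of $\prec$.
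3. Query every edge that is still stored, and predict its observed direction.

### 3.3 Analysis of `LearnOrder`

The progress of `Peel` does not depend on the quality of its selections.

**Lemma 5.** *Suppose $2\le D\le n$ and Assumption 1(a) holds. Then `Peel` makes $O(n\log n)$ queries and deletes at least $|L_x|/12$ entries from $L_x$, for every $x\in X$.*

To bound the mistakes, we track the total weight of the open upper pairs. When this weight is large, rule S.1 finds enough examples for `LearnCap` to keep it from growing. When it is small, even an arbitrary selection does little harm.

**Lemma 6.** *Under Assumption 1, `Peel` makes at most $n(1+4R)$ mistakes in expectation.*

There are $O(\log n)$ stages by Lemma 5, and Theorem 1 follows by summing over them.

## 4 The Exact Orientation Problem

We now remove the remaining mistakes with an algorithm called `Complete`. The proofs for this section are in Appendix B.

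**Theorem 7.** *`LearnOrder` followed by `Complete` runs in polynomial time and always outputs the true orientation. If the width is $k$, the expected number of queries is $O(n\log^2n+nk\log n)$.*

**Corollary 1.** *Generalized sorting can be solved on every graph with $O(n\log^2 n)$ comparisons in expectation.*

### 4.1 `Complete` Algorithm

The input is a prediction. An edge predicted to go from $u$ to $x$ is *owned* by $x$. Let $O_x$ be the set of other endpoints of the edges owned by $x$. Each vertex $x$ scans $O_x$ once, in an independent uniformly random order, and may pause between entries. It keeps the set $K_x$ of scanned entries that precede $x$.

The algorithm maintains an integer $\ell$, initially $1$, and a set $A$ of *settled* vertices, initially empty. The direction of every edge owned by a settled vertex is known, and hence so is the direction of every edge inside $A$. Write $u<_Av$ if $u\ne v$ and there is a directed path from $u$ to $v$ all of whose vertices lie in $A$.

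**Definition 2.** A set $T\subseteq V$ is *admissible* if $T\subseteq A$ and $T$ does not contain $\ell+1$ vertices that are pairwise incomparable under $<_A$.

**Algorithm 3: `Complete`.** Repeat the following round until $A=V$.

1. For each $x\notin A$, as long as $K_x$ is admissible and $O_x$ has an unscanned entry, take the next entry $u$.
   - If $u<_Av$ for some $v\in K_x$, infer $u\prec x$. Otherwise query $\{u,x\}$.
   - If $u\prec x$, add $u$ to $K_x$.
2. Say that $x\notin A$ *finishes* if all of $O_x$ has been scanned and $K_x$ is admissible. Add all finishing vertices to $A$ simultaneously. If there are none, increase $\ell$ by $1$.

**Lemma 8.** *Given a prediction with $M$ mistakes, `Complete` runs in polynomial time and determines the true orientation. If the width is $k$, it makes at most $M+(2k+1)\,n\,(1+\ln n)$ queries in expectation.*

### 4.2 Necessity of the Width Term

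Ordinary sorting shows that the first term of Theorem 7 cannot be reduced below $n\log n$, even for $k=1$. The following standard example shows that the second cannot be reduced below $nk$.

**Theorem 9.** *For every integer $1\le k\le n/2$, there is an instance of width $k$ on which any algorithm that is always correct, for all hidden orders, makes at least $nk/2$ queries.*

## A Missing Proofs from Section 3

### A.1 Section 3.1

**Proof of Lemma 2.** Let $J=\{1,\dots,b\}\cup\{i\}$. Call an index $j\in J$ *extreme for* a vertex $v$ if

- $v\in B_{x_j}$, and
- $x_j<_\pi x_{j'}$ for every $j'\in J\setminus\{j\}$ with $v\in B_{x_{j'}}$.

At most one index is extreme for each $v$, even if some samples coincide. So if $e_j$ is the number of vertices for which $j$ is extreme, then $\sum_{j\in J}e_j\le n$. The samples are i.i.d., and $\pi$ depends only on the set $\{x_1,\dots,x_N\}$. Hence all the $e_j$ have the same distribution, and

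$$\mathbb E\,e_i\le\frac n{b+1}.$$

We claim that if $v\in B_{x_i}$ and $\mathrm{cap}_\pi(v)\ge\mathrm{cap}_\pi(u_i)$, then $i$ is extreme for $v$. Let $z$ be any pivot with $v\in B_z$. Then

$$\mathrm{cap}_\pi(u_i)\le\mathrm{cap}_\pi(v)\le\mathrm{rank}_\pi(z),$$

so there is a pivot $z'\le_\pi z$ with $u_i\in B_{z'}$. Step 1 queried both $\{x_i,u_i\}$ and $\{z',u_i\}$, with answers $x_i\prec u_i$ and $u_i\prec z'$. Since $\pi$ agrees with these answers,

$$x_i<_\pi u_i<_\pi z'\le_\pi z.$$

This holds for every such pivot $z$, which proves the claim.

Assumption 1 gives $|B_{x_i}|\ge D/6$. Given the samples, the event in the lemma therefore has probability at most $6e_i/D$. Taking expectations completes the proof. ∎

**Proof of Lemma 3.** Define $\phi(u,v)\in\mathbb R^P$ by

$$\phi(u,v)_z=\begin{cases}+1&\text{if }u\in B_z,\\-1&\text{if }u\notin B_z\text{ and }v\in B_z,\\0&\text{otherwise.}\end{cases}$$

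This map does not depend on $\sigma$. We have $f_\sigma(u,v)=1$ exactly when $\phi(u,v)=0$, or when the $\sigma$-first nonzero coordinate of $\phi(u,v)$ is $+1$.

We now use the usual encoding of a decision list as a halfspace. Put $\theta_z=2^{-\mathrm{rank}_\sigma(z)}$. Each coordinate of $\theta$ exceeds the sum of all $\sigma$-later coordinates, so

$$f_\sigma(u,v)=\mathbf 1[\theta\cdot\phi(u,v)\ge0].$$

The VC dimension is therefore at most $|P|\le b$. ∎

**Proof of Lemma 4.** Step 1 queries at most $N$ lists, each of length at most $D$.

For the second claim, draw a fresh pair $(x,u)\sim\mu$ and then draw $v$ uniformly from $B_x$. For an order $\sigma$ on $P$, let

$$\mathrm{err}(\sigma)=\Pr_{x,u,v}[f_\sigma(u,v)=1].$$

For the analysis only, also draw $v_i$ uniformly from $B_{x_i}$, independently for each $i>b$.

Condition on the first $b$ samples. This fixes $P$, and hence the class in Lemma 3. The pairs $(u_i,v_i)$ with $i>b$ are then $s$ independent copies of $(u,v)$. Fact 1 bounds the deviation for all orders on $P$ simultaneously, so it covers the restriction of $\pi$, although $\pi$ depends on the samples. Averaging over the first $b$ samples and applying Lemma 2 gives

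$$\mathbb E\,\mathrm{err}(\pi)\le\frac1s\sum_{i=b+1}^N\mathbb E f_\pi(u_i,v_i)+c_0\sqrt{\frac bs}\le\frac{6n}{D(b+1)}+\frac1{400}\le\frac{6}{2000}+\frac1{400}<\frac1{160}.$$

Now let $(x,u)$ be an upper pair with $u\in h(x)$. Since $u\notin B_x$,

$$|h(x)\cap B_x|\le\lceil|L_x|/6\rceil-1<|L_x|/6\le|B_x|/2.$$

Every $v\in B_x\setminus h(x)$ has $\mathrm{cap}_\pi(v)\ge\mathrm{cap}_\pi(u)$, because $h(x)$ consists of entries with the smallest caps. Thus $f_\pi(u,v)=1$ for at least half of the $v\in B_x$. It follows that

$$\mu(\{(x,u):u\in h(x)\})\le2\,\mathrm{err}(\pi),$$

and taking expectations proves the lemma. ∎

### A.2 Section 3.3

**Proof of Lemma 5.** A round makes at most $2ND$ queries in S.1 and at most $ND$ in S.2. The total is at most $3NDR=O(n\log n)$.

Fix $x\in X$, write $L=|L_x|$, and let

$$\Phi=\sum_{u\in L_x}\log_2\omega(x,u).$$

Initially $\Phi=-L\log_2D$. A weight is doubled only when it is less than $1$, so all weights stay below $2$. Hence $\Phi<L$ throughout.

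Suppose that fewer than $L/12$ entries of $L_x$ are closed at the end. Closed pairs are never reopened, so in every round $h(x)$ contains at least $L/6-L/12=L/12$ open entries. Rule U.1 therefore raises $\Phi$ by at least $L/12$. Rule U.2 lowers it by at most $L\log_2(40/39)\le L/24$. After $R$ rounds,

$$\Phi\ge-L\log_2D+\frac{RL}{24}\ge L,$$

a contradiction. ∎

**Proof of Lemma 6.** For each round $t$, define:

- $W_t$, the total weight of the open upper pairs at the start of the round;
- $S_t$, the part of $W_t$ that lies on pairs $(x,u)$ with $u\in h(x)$;
- $M_t$, the number of upper pairs closed in the round.

Let $W_{R+1}$ be the total weight of the open upper pairs at the end. The number of mistakes is $\sum_tM_t$. Each list initially has total weight at most $1$, so $W_1\le n$. A pair has weight at least $1$ when it is closed, so the update rules give

$$W_{t+1}+M_t\le\frac{39}{40}W_t+2S_t. \tag{2}$$

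Condition on the history before round $t$. We claim that

$$\mathbb E\,S_t\le \frac{W_t}{80}+2n. \tag{3}$$

If $W_t\le n$, this follows from $S_t\le W_t$. So suppose $W_t>n$, and let $\mu(x,u)=\omega(x,u)/W_t$ on the open upper pairs.

A trial returns a given open upper pair $(x,u)$ with probability $\omega(x,u)/(nD)$. The number $Y$ of successful trials is therefore binomial, with mean $\lambda=2NW_t/n>2N$. By Chebyshev's inequality,

$$\Pr[Y<N]\le\Pr[Y<\lambda/2]\le\frac4\lambda\le\frac{2n}{W_t}.$$

Since $S_t\le W_t$, this event contributes at most $2n$ to $\mathbb E\,S_t$.

Conditioned on which trials succeed, the returned pairs are i.i.d. from $\mu$. So Lemma 4 applies when $Y\ge N$, and gives $\mathbb E[S_t\mid Y\ge N]\le W_t/80$. This proves (3).

Combining (2) and (3), and removing the conditioning, we get

$$\mathbb E\,W_{t+1}+\mathbb E\,M_t\le\mathbb E\,W_t+4n.$$

Summing over $t$ gives $\sum_t\mathbb E\,M_t\le W_1+4nR\le n(1+4R)$. ∎

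**Proof of Theorem 1.** In every stage, $2\le D\le n$ and Assumption 1(a) holds for both calls to `Peel`. By Lemma 5, each list of length at least $D/2$ loses at least a twelfth of its entries. So every list has length at most $11D/12$ after the stage, and there are $O(\log n)$ stages.

A stage makes at most $nq=O(n\log n)$ queries in step 2(a), and $O(n\log n)$ in its two calls to `Peel`. Step 3 makes at most $n$ queries. The total is $O(n\log^2n)$, and every edge is predicted exactly once. The running time is polynomial, since the algorithm only samples, sorts, computes topological orders, and updates rational weights of $O(\log n)$ bits.

It remains to count mistakes. Condition on the history before a stage. If $|B_x|<|L_x|/3$, then Hoeffding's inequality shows that $x$ is put in $X^-$ with probability at most

$$\exp\big(-2q(1/6)^2\big)\le n^{-3}.$$

The same bound holds for putting $x$ in $X^+$ when $|L_x\setminus B_x|<|L_x|/3$. At most one of these two cases applies to any $x$. Hence, with probability at least $1-n^{-2}$, Assumption 1 holds for $X^-$ under $\prec$ and for $X^+$ under the reverse order.

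The two calls to `Peel` use disjoint sets of lists and fresh randomness. On the event above, Lemma 6 bounds their expected mistakes by $2n(1+4R)$. On its complement there are at most $n^2$ mistakes, which contributes at most $1$ to the expectation. Each stage thus makes $O(n\log n)$ mistakes in expectation, and step 3 makes none. ∎

## B Missing Proofs from Section 4

### B.1 Section 4.1

**Proof of Lemma 8.** Every inference is correct, since $u<_Av$ and $v\in K_x$ imply $u\prec v\prec x$. Let

$$I_x=\{u\in O_x:u\prec x\},$$

so that $\sum_x|O_x\setminus I_x|=M$. Write $A_t$ and $\ell_t$ for the values of $A$ and $\ell$ during round $t$.

We use two monotonicity properties. A subset of an admissible set is admissible. A set that is admissible in one round remains admissible later, since $A$, the relation $<_A$ and $\ell$ only grow.

*The rounds do not depend on the scanning orders.* A vertex $x\notin A_t$ finishes in round $t$ if and only if $I_x$ is admissible in that round. Indeed, if $I_x$ is admissible, then so is $K_x\subseteq I_x$ at every moment of the round, and the scan runs to its end. Conversely, a completed scan has $K_x=I_x$. By induction, the sequence $(A_t,\ell_t)$ is determined by the instance and the prediction.

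*Termination.* Suppose $A_t\ne V$, and let $x$ be the $\prec$-first vertex outside $A_t$. Every vertex preceding $x$ lies in $A_t$. A directed path between two members of $I_x$ uses only vertices preceding $x$. So $I_x\subseteq A_t$, and $<_{A_t}$ agrees with true reachability on $I_x$. If $\ell_t\ge k$, then $I_x$ is admissible and $x$ finishes.

Consequently $\ell_t\le k$ in every round, and there are at most $n+k$ rounds. At the end $A=V$, so all directions are known. Admissibility can be tested in polynomial time by Dilworth's theorem and bipartite matching.

*Number of queries.* The entries of the sets $O_x\setminus I_x$ account for $M$ queries. Fix $x$, let $u_1,u_2,\dots$ be the members of $I_x$ in scanning order, and put $T_i=\{u_1,\dots,u_i\}$.

For $T\subseteq I_x$, let $\tau(T)$ be the first round in which $T$ is admissible. This is finite, monotone in $T$, and does not depend on the scanning orders. After $u_{i-1}$ is scanned, $K_x$ equals $T_{i-1}$ until $u_i$ is scanned. By induction on $i$, the entry $u_i$ is therefore scanned in round $\tau(T_{i-1})$.

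Condition on the set $T_i=T$, so that $u_i$ is uniform in $T$. Let $t=\tau(T)$, and define two subsets that depend only on $T$.

- Let $Y$ be the set of maximal elements of $T$ under $<_{A_t}$. They are pairwise incomparable, so $|Y|\le\ell_t\le k$.
- If $t=1$, let $Y'=\emptyset$. Otherwise $T$ is not admissible in round $t-1$. Let $Y'\subseteq T$ be a witness: either one vertex outside $A_{t-1}$, or $\ell_{t-1}+1$ pairwise incomparable vertices. Then $|Y'|\le k+1$.

Suppose $u_i\notin Y\cup Y'$. Then $Y'\subseteq T_{i-1}\subseteq T$, so $\tau(T_{i-1})=t$. Also, $u_i<_{A_t}v$ for some $v\in Y\subseteq T_{i-1}$. Thus $u_i$ is scanned in round $t$ and its direction is inferred without a query.

It follows that $u_i$ is queried with probability at most $(2k+1)/i$. Summing over $i\le n$ and over $x$ proves the bound. ∎

**Proof of Theorem 7.** Run `Complete`, with fresh randomness, on the prediction of `LearnOrder`. By Lemma 8, the output is always correct. By Theorem 1, the prediction costs $O(n\log^2n)$ queries and has $\mathbb E\,M=O(n\log^2n)$. The expected total number of queries is at most

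$$O(n\log^2n)+\mathbb E\,M+(2k+1)\,n\,(1+\ln n)=O(n\log^2n+nk\log n).$$

Both algorithms run in polynomial time. Corollary 1 is the case $k=1$. ∎

### B.2 Section 4.2

**Proof of Theorem 9.** Divide the vertices into layers of size $k$, allowing the last layer to be smaller. Join every two consecutive layers by a complete bipartite graph, and order the vertices layer by layer. Any two vertices in different layers are joined by a directed path, so the width is $k$. There are $(n-k)k\ge nk/2$ edges.

Consider an edge $\{u,v\}$, with $u$ in the earlier layer. Reordering vertices within layers does not change the orientation, so we may place $u$ last in its layer and $v$ first in its layer. Exchanging $u$ and $v$ then gives a linear order that reverses this edge and no other. An algorithm that does not query $\{u,v\}$ receives the same answers under both orders. To be always correct, it must therefore query every edge. ∎
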